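\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ber}{\mathsf{Ber}}
\newcommand{\XOR}{\mathsf{XOR}}
\newcommand{\LPN}{\mathsf{LPN}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf A computationally efficient reduction\\ from sparse LPN to LPN}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether the hardness of sparse LPN, also known as planted noisy $r$-XOR, implies the hardness of standard learning parity with noise (LPN). We show that it does when the sparse problem has inverse-polynomial noise and is hard up to its conjectured threshold of $n^{r/2}$ equations. More precisely, a polynomial-time algorithm for LPN at any constant noise rate, using any polynomial number of samples, would solve $r$-XOR with noise rate $n^{-\delta}$ from $n^{r/2-\Omega(1)}$ equations. This holds for every $\delta>0$ and every arity $r\ge3$ other than $4$. The reduction also yields hardness of LPN at inverse-polynomial noise rates, transfers subexponential hardness, and rules out attribute-efficient learning of parities.
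\end{abstract}

\section{Introduction}\label{sec:intro}

A system of noisy parity equations consists of coefficient vectors $g_1,\dots,g_N\in\F^n$ and labels $b_i=\ip{g_i}{x}+e_i$, where $x\in\F^n$ is unknown and the errors $e_i$ are independent biased bits. The basic task is to tell such a system from one with uniformly random labels. When the $g_i$ are uniform on $\F^n$, this is \emph{learning parity with noise} (LPN)~\cite{BFKL93}. It is believed to be hard for every polynomial number of equations, and the fastest known algorithm at constant noise takes time $2^{O(n/\log n)}$~\cite{BKW03}. When each $g_i$ has exactly $r$ nonzero entries, it is \emph{sparse LPN}, or planted noisy $r$-XOR~\cite{Fei02,Ale03}. This problem is easy from about $n^{r/2}$ equations and is believed to be hard with polynomially fewer.

Both beliefs support a large amount of cryptography and many lower bounds in learning theory, and they are usually listed as separate assumptions. This raises a basic question.
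\begin{center}
\hfill\emph{Does the hardness of one of the two problems follow from that of the other?}\hfill (Q1)
\end{center}
Bangachev, Bresler, Tiegel and Vaikuntanathan~\cite{BBTV24} addressed one direction. They showed that near-exponential hardness of LPN implies superpolynomial hardness of sparse LPN with growing arity. To our knowledge, no reduction in the other direction was known.
\begin{center}
\hfill\emph{Would an efficient algorithm for LPN solve $r$-XOR below $n^{r/2}$ equations?}\hfill (Q2)
\end{center}

There are two apparent obstacles. An algorithm for LPN expects dense equations, and adding enough sparse equations to obtain a dense one destroys the label. The algorithm may also ask for any polynomial number of equations, while the reduction receives fewer than $n^{r/2}$. We get around both obstacles and answer (Q2) affirmatively for inverse-polynomial noise. We first review earlier work.

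\subsection{Related work}

\paragraph{Reductions into LPN:} Brakerski, Lyubashevsky, Vaikuntanathan and Wichs~\cite{BLVW19} reduce a worst-case decoding problem to LPN with noise $1/2-1/\mathrm{poly}(n)$. Yu and Zhang~\cite{YZ21} reach constant noise from codes of subexponential length. Aggarwal, Gupta, Nguyen, Tan and Vasudevan~\cite{AGNTV26} show that an LPN solver either decodes a given code or distinguishes short sums of the rows of its generator matrix from uniform vectors; see also~\cite{GV26}. Our proof has a similar two-case structure. Their second case, however, holds trivially for a sparse matrix, because short sums of sparse rows are sparse. Several learning problems with uniformly distributed examples also reduce to LPN~\cite{FGKP09}. Finally, the phrase ``sparse LPN'' in the title of~\cite{CDMT24} refers to a sparse \emph{secret}, which is a different problem from ours.

\paragraph{Sparse equations and even covers:} Algorithms at and below the threshold $n^{r/2}$ appear in~\cite{AOW15,RRS17,BHLM26}, and sum-of-squares lower bounds in~\cite{KMOW17}. The low-noise regime is studied in~\cite{CSZ24,BRT25,Ban26} and used for cryptography in~\cite{ABW10,DIJL23,RVV24}. Feige, Kim and Ofek~\cite{FKO06} discovered that well below the threshold there are \emph{short even covers}, that is, small sets of equations whose coefficient vectors sum to zero. No efficient way to find them is known. Applebaum, Barak and Wigderson~\cite{ABW10} planted such a cover in a random $3$-sparse matrix and used it as a decryption key. Their construction is the closest precursor of ours, and Proposition~\ref{prop:plant} is a version of the planting argument of~\cite{FKO06,ABW10}.

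\paragraph{Other related papers:} Replacing uniform coefficient vectors by noisy codewords is a standard step in reductions for learning with errors~\cite{GKPV10,BLPRS13}. The fact that summing independent copies amplifies pseudorandomness is proved in~\cite{MT09}. We prove the form we need by Levin's isolation argument~\cite{Lev87,GNW11}. Sums of LPN instances are also used for hardness amplification in~\cite{AGL26}.

\subsection{Contributions, motivating examples, and organization}

Our main result, Theorem~\ref{thm:main}, turns an LPN distinguisher into an algorithm for $r$-XOR. The reduction uses a whole vector of $m$ labels of a sparse system as the coefficients of \emph{one} dense equation in dimension $m$. A short even cover of the sparse system then plays the role of the LPN secret. The main difficulty is to show that these vectors look like true LPN samples even to someone who knows the cover, without assuming more than plain sparse LPN. We do this by planting the cover on variables whose values can be read off from the input. Three questions illustrate the result, and we return to them in Section~\ref{sec:consequences}.

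\paragraph{Motivation 1} Many constructions need LPN with an unbounded polynomial number of samples, with inverse-polynomial noise, or with subexponential security. Can these forms of LPN be based on sparse LPN?

\paragraph{Motivation 2} The cryptosystem of~\cite{ABW10} uses $3$-XOR with about $n^{1.4}$ equations and noise rate $n^{-0.2}$. Would an algorithm for LPN at one fixed constant noise rate affect this regime?

\paragraph{Motivation 3} A parity of $k$ out of $d$ variables is determined by $O(k\log d)$ noiseless random examples. Whether it can be learned in polynomial time from $\mathrm{poly}(k,\log d)$ examples is a well-known question~\cite{KS06}. Does a negative answer follow from the hardness of planted $r$-XOR?

\medskip
Section~\ref{sec:setup} defines the problems and examines the naive reduction. Section~\ref{sec:amp} gives a general amplification algorithm, and Section~\ref{sec:reduction} uses it to build our reduction. Consequences are in Section~\ref{sec:consequences}, limitations and open questions in Section~\ref{sec:discussion}, and all proofs in Section~\ref{sec:proofs}.

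\section{Background and preliminary observations}\label{sec:setup}

\subsection{Definitions}

An instance of $\XOR_r(n,N,\eta)$ consists of $N$ pairs $(g_i,b_i)$, where the $g_i$ are independent uniform vectors of Hamming weight $r$ in $\F^n$. In the \emph{planted} case, $b_i=\ip{g_i}{x}+e_i$ for a uniform $x\in\F^n$ and independent $e_i\sim\Ber(\eta)$. In the \emph{null} case, the $b_i$ are independent uniform bits. The \emph{advantage} of an algorithm is its acceptance probability in the planted case minus that in the null case. The algorithm \emph{solves} the problem if it errs with probability at most $1/10$ in each case.

The problem $\LPN(d,\tau)$ is defined in the same way, with coefficient vectors uniform on $\F^d$, noise rate $\tau$, and no bound on the number of pairs. In $\LPN_k(d,\tau)$, the secret is instead uniform among vectors of weight $k$. A \emph{$T$-distinguisher} for either problem is an algorithm that runs in time $T$ and has advantage at least $1/T$. An algorithm that recovers the secret yields a distinguisher, since a candidate secret can be tested on fresh pairs. Our lower bounds therefore apply to the search version of LPN too.

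\subsection{Objective}

We want to rule out distinguishers for LPN under the following assumption, whose parameters are an arity $r\ge3$ and a constant $\delta>0$.

\begin{assumption}\label{ass:xor}
For every constant $\gamma>0$, no polynomial-time algorithm solves $\XOR_r(n,n^{r/2-\gamma},n^{-\delta})$.
\end{assumption}

This is the usual conjecture for sparse LPN with constant arity and inverse-polynomial noise; see, for instance,~\cite{BRT25}. It fails when $\delta$ is close to $1$, by Gaussian elimination on a subset of the variables~\cite{CSZ24}. We know of no algorithm that refutes it for any $\delta<1/2$. We need it for just one pair $(r,\delta)$ with $r\ne4$, and $\delta$ may be arbitrarily small.

\subsection{Additional notation}

For a random vector $X$ over $\F$, we write $X^{\oplus j}$ for the sum of $j$ independent copies. The letter $U$ denotes a uniform vector, of a length that is clear from context. The sum of $j$ independent $\Ber(\eta)$ bits is $\Ber(\eta^{(j)})$, where $\eta^{(j)}=(1-(1-2\eta)^j)/2\le j\eta$. We write $(n)_j=n(n-1)\cdots(n-j+1)$. Implicit constants may depend on $r$. Algorithms are randomized and can sample the Bernoulli variables we specify. In asymptotic statements, an algorithm is required to succeed for all sufficiently large dimensions.

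\subsection{How good is adding up sparse equations?}

The natural way to produce a dense equation is to add several sparse ones. A standard counting argument (compare~\cite{AGNTV26}) shows what this costs.

\begin{proposition}\label{prop:naive}
Fix $g_1,\dots,g_N\in\F^n$. Let $a$ be a random sum of at most $w$ of these vectors. If $a$ is within total variation distance $1/2$ of uniform, then $w\ge(n-1)/\log_2(N+1)$.
\end{proposition}

The noise in a sum of $w$ distinct equations has bias $(1-2\eta)^w$. For $\eta=n^{-\delta}$, polynomial $N$ and $w$ as in Proposition~\ref{prop:naive}, this is at most $\exp(-n^{1-\delta-o(1)})$. So this approach falls far short of constant noise.

\section{An oracle amplification algorithm}\label{sec:amp}

An LPN distinguisher consumes many vectors, whereas a sparse system provides a single vector of labels. A hybrid argument bridges this gap with only inverse-polynomial advantage, and we cannot afford the polynomially many repetitions needed to boost it. In this section we restore constant advantage by paying a logarithmic factor in the noise rate.

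We are given a sampler for a random vector $X$ over $\F$ and an oracle for a randomized test $D$ on $M$-tuples of vectors. Set
\begin{equation}\label{eq:L}
\epsilon=\frac1{3M},\qquad L=\lceil\log_2(3M)\rceil+2,\qquad R=\lceil10\epsilon^{-1}\log(4L)\rceil .
\end{equation}
Let $D_0(y)$ be the hybrid test that picks $i\in[M]$ uniformly and runs $D$ on $i-1$ fresh copies of $X^{\oplus L}$, followed by $y$ and by $M-i$ fresh uniform vectors. Define
\[
F_j(c)=\EE D_0(c+X^{\oplus j})-\EE D_0(U),\qquad 0\le j\le L .
\]
By Hoeffding's inequality, $\mathrm{poly}(M)$ calls give an \emph{estimate} of $F_j(c)$ whose absolute error has mean at most $\epsilon/10$ and exceeds $\epsilon/10$ with probability at most $1/(8RL)$.

\medskip
\noindent\hrulefill

\noindent\textbf{Algorithm} $\textsc{amp}(X,D,y)$, where $y$ is the vector to be tested.
\begin{enumerate}
\item Set $(j,c,\theta)=(L,0,\epsilon)$.
\item Draw $R$ copies of $X$ and $R$ copies of $U$, and estimate $F_{j-1}(c+w)$ for each draw $w$. If $j\ge2$ and the estimate for some $w$ has absolute value at least $2\theta+\epsilon/10$, replace $(j,c,\theta)$ by $(j-1,c+w,2\theta)$ and repeat this step.
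\item Let $D_1(w)$ be the test that estimates $F_{j-1}(c+w)$, clips the estimate to a value $f\in[-3\theta,3\theta]$, and outputs $1$ with probability $1/2+f/(6\theta)$ and $0$ otherwise.
\item Compute $s=D_1(X)-D_1(U)$ on fresh draws. Accept with probability $1/2+s\,(D_1(y)-1/2)$.
\end{enumerate}
\noindent\hrulefill

\begin{lemma}\label{lem:amp}
Algorithm \textsc{amp} makes $\mathrm{poly}(M)$ calls to $D$ and to the sampler. The quantity
\[
\Pr\{\textsc{amp}\text{ accepts }y\sim X\}-\Pr\{\textsc{amp}\text{ accepts }y\sim U\}
\]
is always nonnegative. It is at least $1/200$ whenever the acceptance probabilities of $D$ on $M$ independent copies of $X^{\oplus L}$ and on $M$ independent uniform vectors differ by at least $1/3$.
\end{lemma}

Lemma~\ref{lem:amp} is proved in Section~\ref{sec:pf-amp}. It matters that \textsc{amp} uses no advice. In our application $X$ depends on the input matrix, and advice about that matrix could simply name an even cover.

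\section{The reduction}\label{sec:reduction}

Fix $r\ge3$ with $r\ne4$. Let $h=1$ if $r$ is odd and $h=2$ if $r$ is even, and put $\rho=r/h\ge3$. Throughout this section, $k$ is an even integer that exceeds a constant depending on $r$, and
\begin{equation}\label{eq:params}
k\le n^{1/(3r-4)},\qquad m=\left\lceil C_0\,\frac{n^{r/2}}{k^{\rho/2-1}}\right\rceil,\qquad K=\frac{\rho k}{2}.
\end{equation}
Here $C_0$ is a large constant depending only on $r$, and it is fixed before the lower bound on $k$. On a first reading one may take $r=\rho=3$ and $h=1$. We describe three ingredients and then combine them.

\subsection{Detecting a hidden parity}

For nonzero $z\in\F^m$, let $H_{z,\sigma}$ be the law of a vector $y\in\F^m$ such that $\ip{y}{z}\sim\Ber(\sigma)$ and $y$ is uniform given $\ip{y}{z}$. This is the form in which we use the LPN distinguisher.

\begin{proposition}\label{prop:test}
Let $0\le\sigma\le\tau<1/2$ and $T\ge m$. Given a $T$-distinguisher for $\LPN(m,\tau)$ or $\LPN_k(m,\tau)$, there is a test $D$ on $M=O(T^3)$ vectors, running in time $T^{O(1)}$, with the following properties.
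\begin{itemize}
\item[(a)] For every $z$ of weight $k$, it accepts independent draws from $H_{z,\sigma}$ with probability at least $9/10$.
\item[(b)] It accepts independent uniform vectors with probability at most $1/10$.
\end{itemize}
The number $M$ depends only on $T$.
\end{proposition}

\subsection{Planting an even cover}

We describe a row of weight $r$ by an ordered tuple of $r$ distinct indices, cut into $\rho$ consecutive \emph{blocks} of length $h$. Let $Q$ be the law of a matrix $G\in\F^{m\times n}$ with independent uniform rows of this kind. A \emph{block list} is a sequence $V=(v_1,\dots,v_K)$ of elements of $[n]^h$ whose $hK$ entries are all distinct. The planted law $P$ is generated as follows.
\begin{enumerate}
\item Choose a uniform set $Z\subseteq[m]$ of size $k$.
\item Choose independent uniform perfect matchings $\pi=(\pi_1,\dots,\pi_\rho)$ of $Z$, conditioned on their union being a connected multigraph.
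\item Label the $K$ edges of this multigraph, in a fixed order, by a uniform block list $V$. For $i\in Z$ and $a\in[\rho]$, the $a$-th block of row $i$ is the label of the edge of $\pi_a$ at $i$.
\item Fill the rows outside $Z$ with a matrix $G'$ of $m-k$ independent uniform rows.
\end{enumerate}
Every variable in $V$ occurs in exactly two rows of $Z$, so these rows form an even cover. The next result says that a likely event under $P$ has constant probability under $Q$.

\begin{proposition}\label{prop:plant}
For every set $\mathcal E$ of matrices, $P(G\in\mathcal E)^2\le3\,Q(G\in\mathcal E)$.
\end{proposition}

\subsection{Reading off part of the secret}

A reduction that plants a cover itself must also supply labels for the planted rows. For a block list $V$, let $x_V\in\F^K$ have $j$-th entry $\sum_{i\in v_j}x_i$. The labels in question are noisy linear functions of $x_V$. Guessing $x_V$ would cost a factor $2^K$, but at the density~\eqref{eq:params} the input already reveals it for a random $V$.

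\begin{proposition}\label{prop:leak}
There is a $\mathrm{poly}(m)$-time algorithm that maps an instance of $\XOR_r(n,3m,\eta)$ to a block list $V$ and a vector $u\in\F^K$ such that the following hold.
\begin{itemize}
\item[(a)] In the planted case, $V$ is uniform and independent of $x$, and $\Pr\{u\ne x_V\}=O(1/k+k\eta)$.
\item[(b)] In the null case, $V$ and $u$ are uniform and independent.
\end{itemize}
\end{proposition}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For each $r\ge3$ with $r\ne4$, there is a constant $C$ for which the following holds. Let $k\ge C$ be even, let $n$ and $m$ satisfy~\eqref{eq:params}, and let $\tau\in(0,1/2)$ and $T\ge m$. Suppose that
\begin{equation}\label{eq:noise}
\eta\le\frac{\tau}{C\,k\log T}.
\end{equation}
Then, given a $T$-distinguisher for $\LPN(m,\tau)$ or for $\LPN_k(m,\tau)$, one can solve $\XOR_r(n,Cm,\eta)$ in time $T^{O(1)}$.
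\end{theorem}

The proof is in Section~\ref{sec:pf-main}, and the idea is as follows. Run the test $D$ on independent noisy codewords of a matrix $G\sim P$. If it usually accepts, then by Proposition~\ref{prop:plant} it also accepts for a constant fraction of matrices $G\sim Q$, and it thereby tells noisy codewords from uniform vectors. If it usually rejects, then it tells noisy codewords from $H_{z,\sigma}$, where $z$ is the indicator of the cover. Both distributions satisfy the parity check $z$ equally often, so the test must be detecting some other structure. Proposition~\ref{prop:leak} lets us apply this second test to the input.

The number $Cm$ of sparse equations does not depend on $T$. The time and sample complexity of the LPN distinguisher restrict the sparse instance only through the factor $\log T$ in~\eqref{eq:noise}.

\section{Consequences}\label{sec:consequences}

We now answer the three questions of Section~\ref{sec:intro}. In this section $r\ge3$ and $r\ne4$.

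\subsection{Hardness of standard LPN}

\begin{corollary}\label{cor:lpn}
Let $0<c<2\delta/r$, and let $\tau=\tau(d)$ be either $d^{-c}$ or a constant in $(0,1/2)$.
\begin{itemize}
\item[(a)] Under Assumption~\ref{ass:xor}, $\LPN(d,\tau)$ has no $\mathrm{poly}(d)$-distinguisher.
\item[(b)] Suppose that for every $\gamma>0$ there is an $a>0$ such that $\XOR_r(n,n^{r/2-\gamma},n^{-\delta})$ cannot be solved in time $\exp(n^{a})$. Then there is an $a'>0$ such that $\LPN(d,\tau)$ has no $\exp(d^{a'})$-distinguisher.
\end{itemize}
\end{corollary}

The hypothesis concerns a bounded number of equations and constant advantage. The conclusion excludes even inverse-polynomial advantage, with as many samples as the running time allows.

\subsection{Planted $3$-XOR near $n^{1.4}$ equations}

\begin{corollary}\label{cor:abw}
Suppose that $\LPN(d,\tau)$ has a $\mathrm{poly}(d)$-distinguisher for some constant $\tau\in(0,1/2)$. If $n^{-1/5}\le\eta=o(1/\log n)$, then $\XOR_3(n,N,\eta)$ can be solved in polynomial time with $N=O(n^{3/2}\sqrt{\eta\log n})$.
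\end{corollary}

At $\eta=n^{-0.2}$ this gives $N=O(n^{1.4}\sqrt{\log n})$. Up to the logarithmic factor, an algorithm for LPN would thus solve the decision version of the $3$-XOR problem used in~\cite{ABW10}.

\subsection{Attribute-efficient learning of parities}

Say that an algorithm \emph{learns sparse parities} if, given $k$ and uniform noiseless examples of any parity of $k$ out of $d$ variables, it outputs with probability at least $9/10$ a circuit that has error at most $1/4$.

\begin{corollary}\label{cor:attr}
Let $0<c<2\delta/r$. Under Assumption~\ref{ass:xor}, no $\mathrm{poly}(d)$-time algorithm learns sparse parities from $\mathrm{poly}(k)\,d^{c}$ examples. In particular, none does so from $\mathrm{poly}(k,\log d)$ examples.
\end{corollary}

\section{Discussion}\label{sec:discussion}

We have shown that the conjectured threshold for sparse LPN with inverse-polynomial noise implies the hardness of standard LPN. Several cases of (Q2) remain open.

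First, our reduction needs an even cover of size $k\ll1/\eta$. It therefore says nothing about sparse LPN with constant noise, or with so few equations that all even covers are much longer than $1/\eta$. Some cryptographic constructions use only these more conservative parameters.

Second, we do not cover $r=4$. For even $r$ the equations determine only sums of an even number of variables, which is why our blocks have length two. When $r=4$ this leaves $\rho=2$, and~\eqref{eq:params} gives no saving over $n^{r/2}$.

Third, for $\delta<1/2$ the exponent $c$ in Corollary~\ref{cor:lpn} is below $1/3$. We thus do not reach the noise rate $d^{-1/2}$ of Alekhnovich's cryptosystem~\cite{Ale03}. It would also be interesting to obtain LPN over large fields, which is assumed together with sparse LPN in the obfuscation scheme of~\cite{RVV24}.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:naive}}

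The vector $a$ takes at most $(N+1)^w$ values. A distribution within distance $1/2$ of uniform has at least $2^{n-1}$ points in its support. \qed

\subsection{Proof of Lemma~\ref{lem:amp}}\label{sec:pf-amp}

Step 2 runs at most $L$ times, which gives the bound on the number of calls. Condition on the final state $(j,c,\theta)$, which is independent of $y$, and let $\Delta=\EE D_1(X)-\EE D_1(U)$. Since $\EE s=\Delta$ and $s$ is independent of $D_1(y)$, the conditional difference of acceptance probabilities is $\Delta^2\ge0$. It remains to show that $|\Delta|\ge1/10$ with probability at least $1/2$ under the hypothesis on $D$.

Telescoping over the hybrids gives $|F_L(0)|\ge\epsilon$. Directly from the definition,
\begin{equation}\label{eq:F}
|F_j(c)|\le1,\qquad \EE F_{j-1}(c+X)=F_j(c),\qquad \EE F_{j-1}(c+U)=0 .
\end{equation}
In each round of Step 2, let $B=\{w:|F_{j-1}(c+w)|>3\theta\}$. Consider the following two events.
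\begin{itemize}
\item[(i)] Every estimate made in Step 2 has error at most $\epsilon/10$.
\item[(ii)] In every round in which $B$ has probability above $\epsilon/10$ under $X$ or under $U$, some draw lies in $B$.
\end{itemize}
Event (i) fails with probability at most $2RL/(8RL)=1/4$. Event (ii) fails with probability at most $L(1-\epsilon/10)^R\le1/4$. Assume that both hold.

By (i), the inequality $|F_j(c)|\ge\theta$ is maintained throughout. Hence $2^{L-j}\epsilon=\theta\le1$, and~\eqref{eq:L} gives $j\ge2$. The loop therefore ends because no estimate reaches $2\theta+\epsilon/10$. A draw in $B$ would have produced an estimate of absolute value above $3\theta-\epsilon/10\ge2\theta+\epsilon/10$. So by (ii), the final set $B$ has probability at most $\epsilon/10$ under both $X$ and $U$.

Clipping changes $F_{j-1}(c+w)$ only when $w\in B$, and then by at most $1$. Clipping is also $1$-Lipschitz, so using an estimate changes the mean by at most a further $\epsilon/10$. By~\eqref{eq:F}, the mean of $f$ in Step 3 is within $\epsilon/5$ of $F_j(c)$ when $w\sim X$, and within $\epsilon/5$ of $0$ when $w\sim U$. As $\theta\ge\epsilon$, we obtain $|\Delta|\ge(\theta-2\epsilon/5)/(6\theta)\ge1/10$. \qed

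\subsection{Proof of Proposition~\ref{prop:test}}

Draw a uniform $w\in\F^m$. For each input vector $y$, draw a uniform bit $\beta$ and a bit $\xi\sim\Ber\big(\frac{\tau-\sigma}{1-2\sigma}\big)$, and form the pair
\[
(a,b)=(y+\beta w,\ \beta+\xi).
\]
If $y$ is uniform, then so is $(a,b)$. Suppose that $y\sim H_{z,\sigma}$ and $\ip{w}{z}=1$, and put $e=\ip{y}{z}$. Given $e$, the vector $y$ is uniform on a coset of $z^\perp$, so $a$ is uniform on $\F^m$ and independent of $e$. Moreover $b=\ip{a}{z}+e+\xi$, and $e+\xi\sim\Ber(\tau)$. Thus $(a,b)$ is an LPN sample with secret $z$ and noise rate $\tau$.

Split the pairs into $O(T^2)$ batches of size $T$, and rerandomize the secret in each batch. For $\LPN(m,\tau)$, add $\ip{a}{s'}$ to the labels, with a fresh uniform $s'$ for each batch. For $\LPN_k(m,\tau)$, apply a fresh uniform permutation to the coordinates. The batches are now independent planted instances if the inputs come from $H_{z,\sigma}$ and $\ip wz=1$. They are independent null instances if the inputs are uniform.

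Run the distinguisher on these batches and on equally many simulated null instances. Report a parity if the first acceptance frequency exceeds the second by at least $1/(2T)$. By Hoeffding's inequality, this is correct with probability at least $99/100$ in both situations.

The test $D$ repeats the procedure five times, with fresh inputs and independent vectors $w$, and accepts if any repetition reports a parity. It accepts uniform inputs with probability at most $5/100$. It rejects inputs from $H_{z,\sigma}$ with probability at most $1/32+1/100$. \qed

\subsection{Proof of Proposition~\ref{prop:plant}}

By the Cauchy--Schwarz inequality, it suffices to show that $\EE_Q(\mathrm dP/\mathrm dQ)^2\le3$, where $P$ denotes the marginal law of $G$. A fixed subset of $Z$ of size $2w$ is a union of edges of a uniform perfect matching with probability
\begin{equation}\label{eq:pw}
p_w=\frac{\binom{k/2}{w}}{\binom{k}{2w}}=\frac{(2w-1)!!}{(k-1)(k-3)\cdots(k-2w+1)}\le(2w-1)!!\left(\frac{2e}{k}\right)^{w}.
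\end{equation}
For the inequality, note that the denominator consists of the $w$ largest factors of $(k-1)!!$, and that $(k-1)!!\ge(k/2)!\ge(k/2e)^{k/2}$.

\paragraph{Removing the conditioning.} We have $\rho\ge3$ and $\binom{k}{2w}\ge\binom{k/2}{w}^2$. So the union of $\rho$ unconditioned matchings is disconnected with probability at most
\[
\sum_{1\le w\le k/4}\binom{k}{2w}p_w^3\le\sum_{1\le w\le k/4}\binom{k/2}{w}^{-1}=O(1/k).
\]
Put $\nu=n^h$, write $G_{i,a}$ for the $a$-th block of row $i$, and define
\[
\Lambda_{Z,\pi}(G)=\prod_{a=1}^{\rho}\ \prod_{\{i,i'\}\in\pi_a}\nu\cdot\mathbf 1\{G_{i,a}=G_{i',a}\}.
\]
Given $(Z,\pi)$, each possible value of the planted rows has probability $1/(n)_{hK}$ under $P$, and probability at least $n^{-rk}=\nu^{-2K}$ under $Q$. The conditional density is therefore at most $(n^{hK}/(n)_{hK})\Lambda_{Z,\pi}=(1+O(k^2/n))\Lambda_{Z,\pi}$.

Let $Q_0$ be the law under which all indices in all rows are independent and uniform on $[n]$. On any $2k$ rows, the density of $Q$ with respect to $Q_0$ is at most $1+O(k/n)$. Since $k\le n^{1/5}$, these bounds give
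\begin{equation}\label{eq:second}
\EE_Q\Big(\frac{\mathrm dP}{\mathrm dQ}\Big)^2\le(1+O(1/k))\ \EE_{Z,\pi,Z',\pi'}\,\EE_{Q_0}\big[\Lambda_{Z,\pi}\Lambda_{Z',\pi'}\big].
\end{equation}
Here $(Z,\pi)$ and $(Z',\pi')$ are independent, and the matchings are no longer conditioned.

\paragraph{Counting cycles.} The multigraph $\pi_a\cup\pi'_a$ is a disjoint union of paths and cycles, where a doubled edge counts as a cycle. Each cycle makes exactly one of the equality constraints redundant. Hence the inner expectation in~\eqref{eq:second} equals $\prod_a\nu^{\cyc(\pi_a\cup\pi'_a)}$, where $\cyc$ counts cycles. Given $|Z\cap Z'|=j$, its mean is $\phi(j)^\rho$, where $\phi(j)=\EE\,\nu^{\cyc(\pi_1\cup\pi'_1)}$. All cycles lie in $Z\cap Z'$, so $\phi(0)=1$.

Let $j\ge1$. Expand $\nu^{\cyc}$ as the sum of $(\nu-1)^{|\mathcal C|}$ over all sets $\mathcal C$ of cycles. These sets correspond to the subsets $W\subseteq Z\cap Z'$ that are unions of edges in both matchings. Given that a set $W$ of size $2w$ has this property, the two restrictions are independent uniform perfect matchings of $W$. Expose the second one edge by edge. When $2i$ points remain, the next edge closes a cycle with probability $1/(2i-1)$. So the conditional mean of $(\nu-1)^{|\mathcal C|}$ is
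\[
\prod_{i=1}^w\frac{\nu-1+2i-2}{2i-1}\le\frac{(2\nu)^w}{(2w-1)!!}.
\]
Using~\eqref{eq:pw} and $\binom{j}{2w}(2w-1)!!\le(j^2/2)^w/w!$, we get
\[
\phi(j)\le\sum_{0\le w\le j/2}\binom{j}{2w}p_w^2\,\frac{(2\nu)^w}{(2w-1)!!}
\le\sum_{0\le w\le j/2}\frac{(j/2)^w}{w!}\Big(\frac{8e^2\nu j}{k^2}\Big)^{w}
\le\Big(\frac{8e^3\nu j}{k^2}\Big)^{j/2}.
\]
The last step uses $k^2\le\nu$.

\paragraph{Summing over overlaps.} We have $\Pr\{|Z\cap Z'|=j\}\le\binom kj(k/m)^j\le(ek^2/(jm))^j$. Since $\nu^{\rho/2}=n^{r/2}$ and $j\le k$,
\[
\Pr\{|Z\cap Z'|=j\}\,\phi(j)^\rho
\le\left[e(8e^3)^{\rho/2}\,\frac{n^{r/2}}{m}\Big(\frac{j}{k^2}\Big)^{\rho/2-1}\right]^j
\le\left[\frac{e(8e^3)^{\rho/2}}{C_0}\right]^j\le2^{-j}
\]
for $C_0$ large enough. The right side of~\eqref{eq:second} is thus at most $2(1+O(1/k))\le3$. \qed

\subsection{Proof of Proposition~\ref{prop:leak}}

Let $t=3$ if $r$ is odd and $t=2$ if $r$ is even, and form $t$ disjoint groups of $m$ equations. A \emph{tuple} consists of one equation from each group. It is \emph{good} if its coefficient vectors sum to a vector of weight $h$. Two distinct good tuples \emph{conflict} if the supports of their sums intersect.

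\paragraph{Algorithm.} List the good tuples that are in no conflict. If there are fewer than $K$, output an independent uniform pair $(V,u)$. Otherwise choose $K$ of them uniformly, in random order. Let $v_j$ be the support of the sum of the $j$-th chosen tuple, in random order, and let $u_j$ be the sum of its labels.

\paragraph{There are enough tuples.} A fixed tuple is good with probability $p=\Theta(n^{-(tr-h)/2})$. For even $r$ this is because $p=r(n-r)/\binom nr$. For odd $r$, the first two supports must share $(r+1)/2$ or $(r-1)/2$ points. These cases have probabilities $\Theta(n^{-(r+1)/2})$ and $\Theta(n^{-(r-1)/2})$, and the third vector then completes a good tuple with probability $\Theta(n^{1-r})$ and $\Theta(n^{-r})$, respectively. The expected number of good tuples is therefore
\[
\mu=m^tp=\Theta\big(C_0^t\,n^{h/2}\,k^{-t(\rho/2-1)}\big).
\]
The bound on $k$ in~\eqref{eq:params} implies $k^{1+t(\rho/2-1)}\le n^{h/2}$, so $\mu\ge4K$ when $C_0$ is large enough. With $C_0$ fixed, we also have $\mu=O(n/k)$ and $n\le m=O(n^{r/2})$.

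By symmetry, a tuple is good with probability $p$ conditionally on any one of its coefficient vectors. So two tuples that share at most one equation are good independently. Distinct tuples can share two equations only if $t=3$, and two given vectors have at most $n$ good completions. Hence the expected number of ordered pairs of distinct good tuples sharing two equations is at most
\[
\mu_2=3\mu mn\Big/\binom nr=O(\mu/\sqrt n).
\]
The number of good tuples thus has variance at most $\mu+\mu_2=O(\mu)$. By Chebyshev's inequality, it is at least $\mu/2$ with probability $1-O(1/k)$.

Separating pairs that share zero, one or two equations, the expected number of ordered conflicting pairs is at most
\[
h^2\mu^2/n+t\mu^2/m+\mu_2=O(\mu/k).
\]
By Markov's inequality, there are at most $\mu/4$ of them with probability $1-O(1/k)$. On both events, at least $\mu/4\ge K$ good tuples are in no conflict.

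\paragraph{The law of the output.} The selection ignores the labels, and the law of $V$ is invariant under permutations of $[n]$. So $V$ is uniform, and in the planted case it is independent of $x$. If the selection succeeds, then $u=x_V$ unless one of the at most $tK$ selected equations is noisy. This has probability at most $tK\eta$, which proves (a).

The sums of the chosen tuples have disjoint nonempty supports. Hence the tuples, viewed as indicator vectors of sets of equations, are linearly independent. In the null case $u$ is therefore uniform given all coefficient vectors and all random choices made in the selection. This proves (b). \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:pf-main}

Take $M$ from Proposition~\ref{prop:test} and $L=O(\log T)$ from~\eqref{eq:L}, and set $\sigma=\eta^{(Lk)}$. For large $C$, condition~\eqref{eq:noise} gives $\sigma\le Lk\eta\le\tau$. Let $D$ be the test of Proposition~\ref{prop:test} for this $\sigma$. For a matrix $G\in\F^{m\times n}$, let $X_G=Gx+e$, where $x$ is uniform and $e\sim\Ber(\eta)^m$. Define
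\[
\alpha(G)=\Pr\{D\text{ accepts }M\text{ independent copies of }X_G^{\oplus L}\}.
\]
We describe two algorithms. Both begin by ordering the support of each input equation at random.

\paragraph{Algorithm A.} Take $m$ input equations, with matrix $G$ and label vector $b$. Run $\textsc{amp}(X_G,D,b)$.

Here $G\sim Q$. Given $G$, the vector $b$ is distributed as $X_G$ in the planted case and is uniform in the null case. If $\alpha(G)\ge1/2$, then Proposition~\ref{prop:test}(b) shows that the hypothesis of Lemma~\ref{lem:amp} holds. All other matrices contribute a nonnegative amount, so
\begin{equation}\label{eq:A}
\mathrm{advantage}(A)\ge\frac{1}{200}\,Q\{\alpha(G)\ge1/2\}.
\end{equation}

\paragraph{Algorithm B.} Apply Proposition~\ref{prop:leak} to $3m$ input equations to obtain $(V,u)$. Take $m-k$ further input equations, with matrix $G'$ and label vector $b'$. Sample $Z$ and $\pi$ as in the definition of $P$, and assemble $G$ from $(Z,\pi,V,G')$. Then $G\sim P$ in both the planted and the null case. Given these data, we can sample the random vector
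\[
Y=(x_V,\ G'x+e')\in\F^{K}\times\F^{m-k},\qquad x\text{ uniform},\quad e'\sim\Ber(\eta)^{m-k}.
\]
Define a randomized map $\Phi:\F^K\times\F^{m-k}\to\F^m$. On input $(w,w')$, it copies $w'$ to the coordinates outside $Z$. At $i\in Z$, it places the sum of $w_j$ over the $\rho$ edges $j$ at $i$, plus a fresh $\Ber(\eta^{(L)})$ bit. Let $D\circ\Phi$ apply $\Phi$ independently to each of its $M$ inputs and then run $D$. Algorithm B runs $\textsc{amp}(Y,D\circ\Phi,(u,b'))$.

Let $z$ be the indicator vector of $Z$. We claim that
\begin{equation}\label{eq:Phi}
\Phi(Y^{\oplus L})\ \text{has the law of}\ X_G^{\oplus L},\qquad\text{and}\qquad\Phi(U)\sim H_{z,\sigma}.
\end{equation}
For the first claim, note that $Y^{\oplus L}$ has the same form as $Y$, with noise rate $\eta^{(L)}$. Row $i\in Z$ of $G$ is the union of the blocks on the edges at $i$. So $\Phi(Y^{\oplus L})$ is $Gx$ plus independent $\Ber(\eta^{(L)})$ noise, with $x$ uniform, as required.

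For the second claim, the noiseless part of $\Phi$ on $Z$ is multiplication by the vertex--edge incidence matrix of a connected multigraph. The image of this matrix is the space of vectors of even weight. On $Z$, the vector $\Phi(U)$ is thus a uniform even-weight vector plus independent noise of rate $\eta^{(L)}$. Its parity is $\Ber(\eta^{(Lk)})$, and it is uniform given that parity. The remaining coordinates are uniform and independent of these. This proves~\eqref{eq:Phi}.

By~\eqref{eq:Phi} and Proposition~\ref{prop:test}(a), the test $D\circ\Phi$ accepts copies of $Y^{\oplus L}$ with probability $\alpha(G)$ and uniform vectors with probability at least $9/10$. So the hypothesis of Lemma~\ref{lem:amp} holds whenever $\alpha(G)<1/2$.

Now condition on $(Z,\pi,V,G')$. In the null case, $(u,b')$ is uniform by Proposition~\ref{prop:leak}(b). In the planted case, the secret $x$ of the input is independent of these data, so $(x_V,b')$ has the law of $Y$. By Proposition~\ref{prop:leak}(a), using $u$ in place of $x_V$ changes the overall acceptance probability by $O(1/k+k\eta)=O(1/C)$. Therefore
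\begin{equation}\label{eq:B}
\mathrm{advantage}(B)\ge\frac1{200}\,P\{\alpha(G)<1/2\}-O(1/C).
\end{equation}

\paragraph{Combining the two algorithms.} If $P\{\alpha(G)<1/2\}<1/2$, then Proposition~\ref{prop:plant} gives $Q\{\alpha(G)\ge1/2\}\ge1/12$. So the two probabilities in~\eqref{eq:A} and~\eqref{eq:B} always sum to at least $1/12$. The algorithm that runs A or B according to a fair coin uses at most $4m$ equations, and its advantage is at least $1/4800-O(1/C)\ge1/5000$.

Finally, split the input into a large constant number of batches of $4m$ equations. In each batch, add $\ip{g_i}{x'}$ to the labels, with a fresh uniform $x'$. This makes the batches independent instances. Run the combined algorithm on them and on equally many simulated null instances. Accept if the first acceptance frequency exceeds the second by at least $1/10000$. By Hoeffding's inequality, both error probabilities are at most $1/10$. For large $C$ we have used at most $Cm$ equations, and the running time is $\mathrm{poly}(m,T)=T^{O(1)}$. \qed

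\subsection{Proof of Corollary~\ref{cor:lpn}}

Fix $0<\zeta<\min\{(\delta-cr/2)/2,\ 1/(3r-4)\}$, and let $k$ be the largest even integer at most $n^\zeta$. Since $\rho/2-1\ge1/2$, for large $n$ we have $Cm\le n^{r/2-\gamma}$ with $\gamma=\zeta/4$. Also $\tau(m)\ge m^{-c}\ge n^{-cr/2}$. Hence $\eta=n^{-\delta}$ satisfies~\eqref{eq:noise} for large $n$ whenever $\log T\le n^{\zeta}$. For such $T\ge m$, Theorem~\ref{thm:main} turns a $T$-distinguisher for $\LPN(m,\tau(m))$ into an algorithm that solves $\XOR_r(n,n^{r/2-\gamma},n^{-\delta})$ in time $T^{O(1)}$.

For (a), take $T=\mathrm{poly}(m)$. For (b), let $a$ correspond to this $\gamma$, and take $T=\exp(m^{a'})$ with $a'r/2<\min\{a,\zeta\}$. \qed

\subsection{Proof of Corollary~\ref{cor:abw}}

Here $\log T=O(\log n)$. Let $k$ be the largest even integer at most $c'/(\eta\log n)$, for a small constant $c'>0$. Then $k\to\infty$, $k\le n^{1/5}$, and~\eqref{eq:noise} holds. Theorem~\ref{thm:main} uses $O(n^{3/2}/\sqrt k)=O(n^{3/2}\sqrt{\eta\log n})$ equations. \qed

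\subsection{Proof of Corollary~\ref{cor:attr}}

Suppose that a learner uses $S=O(k^{q}d^{c})$ examples for a constant $q$, and set $\tau=1/(100(S+1))$. Run it on $S$ pairs from $\LPN_k(d,\tau)$, using a constant hypothesis if it fails to return one in time. Accept if the hypothesis predicts the label of one further pair. In the null case this happens with probability $1/2$. In the planted case, all $S+1$ labels are correct with probability at least $99/100$, so we accept with probability at least $\frac9{10}\cdot\frac34-\frac1{100}>0.6$. This is a $\mathrm{poly}(d)$-distinguisher.

Choose $0<\zeta<1/(3r-4)$ with $(q+1)\zeta+cr/2<\delta$. Let $k$ be the largest even integer at most $n^\zeta$, and let $d=m$. For large $n$, the rate $\eta=n^{-\delta}$ satisfies~\eqref{eq:noise} and $Cm\le n^{r/2-\zeta/4}$. Theorem~\ref{thm:main} then contradicts Assumption~\ref{ass:xor}. \qed

\end{document}
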